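\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Wf}{W_{\mathrm{f}}}
\newcommand{\Sf}{S_{\mathrm{f}}}
\newcommand{\fW}{{}^{\mathrm{f}}W}
\newcommand{\uw}{\underline{w}}
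\newcommand{\uv}{\underline{v}}
\newcommand{\ux}{\underline{x}}
\newcommand{\Til}{\mathbb{T}}
\newcommand{\hP}{\widehat{P}}
\newcommand{\simto}{\xrightarrow{\sim}}
\newcommand{\atp}{\otimes_{\delta=p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\Kar}{Kar}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Loc}{Loc}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Tilting modules and the singular Hecke category]{Tilting modules and the singular Hecke category in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
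Riche and Williamson conjectured that the affine Hecke category acts on the principal block of a reductive group when the characteristic $p$ exceeds the Coxeter number, and predicted a singular version for all $p$. We prove such a version for every reductive group, every prime and every block. It holds over the $p$-adic integers (with a cube root of unity adjoined if $p=2$): the singular Hecke $2$-category acts by translation functors, and the loop rotation parameter $\delta$ acts as $p$. We then show that the tilting modules in any block are obtained by setting $\delta=p$ in an explicit antispherical category of Soergel bimodules over $\Z[\delta]$, which does not depend on $p$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $G$ be a connected reductive group in characteristic $p$, with Coxeter number $h$. For $p>h$, Riche and Williamson \cite{RW1} conjectured that the wall-crossing functors extend to an action of the affine Hecke category on the principal block of $G$. Their main theorem says that, given this action, the tilting modules in that block form the antispherical quotient of the Hecke category, with its grading forgotten. They constructed the action for $\mathrm{GL}_n$. The conjecture was later proved by Bezrukavnikov--Riche \cite{BR} and by Ciappara \cite{Ci}.

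For $p<h$ there are no regular weights, hence no wall-crossing functors. The first footnote of \cite{RW1} predicts a version of the conjecture for every $p$, involving singular variants of the Hecke category. We prove such a version, together with the corresponding form of the main theorem of \cite{RW1}. With no restriction on $p$, on $G$ or on the blocks, we show the following.
\begin{enumerate}
\item The singular Hecke $2$-category acts on the blocks of $G$, and its generating $1$-morphisms act by the translation functors.
\item The tilting modules in each block are described by an antispherical category of Soergel bimodules defined over $\Z[\delta]$.
\item Both statements hold over a $p$-adic ring. The prime $p$ enters only through the substitution $\delta=p$.
\end{enumerate}

\subsection{The categorical action}\label{ss:intro-action}

Fix a prime $r\neq p$. Let $\OO$ be the ring of integers of a finite extension of $\Q_p$ containing a nontrivial $r$-th root of unity, and let $k$ be its residue field. One can take $\OO=\Z_p$ and $r=2$ if $p$ is odd, and $\OO=\Z_2[\sqrt{-3}]$ replaced by its normalization, with $r=3$, if $p=2$. Throughout, $\Lambda$ is either $\OO$ or a field containing $k$. In particular $\Lambda$ can be any algebraically closed field of characteristic $p$.

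Let $G$ be a split connected reductive group over $\OO$, with weight lattice $\bX$, roots $\Phi\supset\Phi^+$ and Weyl group $\Wf$. The affine Weyl group $W=\Wf\ltimes\Z\Phi$ acts on $\bX$ by $vt_\gamma\bullet\lambda=v(\lambda+p\gamma+\rho)-\rho$, with fundamental domain
\[
\overline{C}=\{\lambda\in\bX \mid 0\le\langle\lambda+\rho,\alpha^\vee\rangle\le p \text{ for all }\alpha\in\Phi^+\}.
\]
Let $S\subset W$ be the corresponding set of simple reflections, let $\Sf=S\cap\Wf$, and let $\fW$ be the set of $w$ that are minimal in $\Wf w$. A subset $J\subset S$ is \emph{finitary} if it generates a finite group $W_J$. The stabilizer of $\lambda\in\overline C$ is $W_{J_\lambda}$ for a finitary subset $J_\lambda$.

Write $\Delta(\nu)$, $\nabla(\nu)$ and $\Til(\nu)$ for the Weyl, induced and indecomposable tilting modules of highest weight $\nu$. By the linkage principle, the category of $G_\Lambda$-modules that are finitely generated over $\Lambda$ is a direct sum of subcategories $\Rep_\lambda(G_\Lambda)$, $\lambda\in\overline C$. The one labelled by $\lambda$ contains the $\Delta(\nu)$ with $\nu\in W\bullet\lambda$. We call these subcategories \emph{blocks}, although they may be decomposable, and write $\Tilt_\lambda(G_\Lambda)$ for the tilting modules in them. For $\lambda,\mu\in\overline C$, let $\nu$ be the dominant $\Wf$-conjugate of $\mu-\lambda$ and put
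\[
T_\lambda^\mu=\pr_\mu(-\otimes\Til(\nu))\colon \Rep_\lambda(G_\Lambda)\to\Rep_\mu(G_\Lambda).
\]
Over a field this is the usual translation functor \cite[II.7.6, Remark 1]{Ja}.

Let $H$ be the simply connected semisimple group whose coroot system is $\Phi$, over an algebraically closed field $\F$ of characteristic $r$. Let $LH=H(\F(\!(z)\!))$, and let $\Gm$ act by loop rotation, $t\cdot g(z)=g(t^{-1}z)$. Let $P_\varnothing\subset H(\F[\![z]\!])$ be the preimage of the negative Borel subgroup. For $J$ finitary, let $P_J\supset P_\varnothing$ be the associated parahoric subgroup, and put $\Fl_J=LH/P_J$ and $\hP_J=P_J\rtimes\Gm$.

For $I,J$ finitary, let $\cB_{I,J}$ be the constant \'etale sheaf $\OO$ on the closed orbit $P_IP_J/P_J$, viewed in the $\hP_I$-equivariant derived category of $\Fl_J$. The \emph{singular Hecke $2$-category} $\cH$ has the finitary subsets as objects. The objects of $\cH(I,J)$ are the convolutions
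\[
\cB_{I_0,I_1}\star\cB_{I_1,I_2}\star\cdots\star\cB_{I_{n-1},I_n}\qquad(I_0=I,\ I_n=J),
\]
and the morphisms from $\cE$ to $\cE'$ are $\bigoplus_m\Hom(\cE,\cE'[2m])$. This $2$-category is linear over $\mathsf H^\bullet_{\Gm}(\pt)=\OO[\delta]$.

\begin{thm}\label{thm:action}
The $2$-category $\cH$ acts on the right on the blocks of $G_\Lambda$. More precisely, for $\lambda,\mu\in\overline C$ there is an $\OO$-linear functor from $\cH(J_\lambda,J_\mu)$ to the category of exact $\Lambda$-linear functors $\Rep_\lambda(G_\Lambda)\to\Rep_\mu(G_\Lambda)$. These functors are coherently compatible with composition and units, and:
\begin{enumerate}
\item $\cB_{J_\lambda,J_\mu}$ acts by a functor isomorphic to $T_\lambda^\mu$;
\item $\delta$ acts as multiplication by $p$.
\end{enumerate}
\end{thm}

The intermediate subsets $I_1,\dots,I_{n-1}$ are arbitrary. They need not be of the form $J_\nu$, and for small $p$ few subsets are.

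Suppose that $p>h$, that $\lambda$ is regular and that $\Lambda$ is a field. Then $\delta$ acts by zero, and $\cB_{\varnothing,\{s\}}\star\cB_{\{s\},\varnothing}$ acts by the wall-crossing functor of $s$. By \cite[\S10.7]{RW1}, the convolutions of these objects form, modulo $\delta$ and up to shifts, the diagrammatic Bott--Samelson category. So Theorem~\ref{thm:action} contains the theorem of \cite{BR,Ci}.

\subsection{Tilting modules and the antispherical category}\label{ss:intro-asph}

The second result can be stated without geometry. Let $W$ act on $\Z\Phi\oplus\Z$ by
\[
vt_\gamma\cdot(\eta,n)=(v(\eta+n\gamma),n).
\]
This action is faithful and does not involve $p$. Put $\bY=\Hom(\Z\Phi,\Z)$, write $\delta$ for the coordinate $n$, and let $R=\mathrm{Sym}_\Z(\bY\oplus\Z\delta)$, with generators in degree $2$. Write $R^J$ for the $W_J$-invariants. To an expression $\uw=(s_1,\dots,s_n)$ in $S$ attach the Bott--Samelson bimodule
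\[
B_{\uw}=R\otimes_{R^{s_1}}R\otimes_{R^{s_2}}\cdots\otimes_{R^{s_n}}R.
\]
For $J$ finitary, let $\cS_J$ be the category whose objects are the expressions, and whose morphisms $\uv\to\uw$ are all homomorphisms of $(R,R^J)$-bimodules $B_{\uv}\to B_{\uw}$. The \emph{singular antispherical category} $\cA_J$ is the quotient of $\cS_J$ by the span of
\begin{itemize}
\item the morphisms $y\cdot f$, with $y\in\bY$ acting on the left;
\item the morphisms that factor through an expression whose first letter is in $\Sf$.
\end{itemize}
It is a graded $\Z[\delta]$-linear category. For $I\subset J$, restriction from $R^I$ to $R^J$ gives a functor $\cA_I\to\cA_J$.

We write $-\atp\Lambda$ for extension of scalars along the map $\Z[\delta]\to\Lambda$, or $\OO[\delta]\to\Lambda$, that sends $\delta$ to $p$. We write $\Kar$ for the Karoubi envelope of the additive hull.

\begin{thm}\label{thm:asph}
\begin{enumerate}
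\item The morphism spaces of $\cA_J$ are free of finite rank over $\Z[\delta]$.
\item For every $\lambda\in\overline C$ there is an equivalence of $\Lambda$-linear categories
\[
\Kar(\cA_{J_\lambda}\atp\Lambda)\simto\Tilt_\lambda(G_\Lambda).
\]
If $x$ is minimal in $xW_{J_\lambda}$ and $x\bullet\lambda$ is dominant, then $\Til(x\bullet\lambda)$ is a summand of the image of any reduced expression for $x$.
\item If $J_\lambda\subset J_\mu$, these equivalences identify $T_\lambda^\mu$ with restriction, and hence $T_\mu^\lambda$ with its adjoint.
\end{enumerate}
\end{thm}

The proof also shows that $\cH$ acts on the left-hand sides in (2), and that the equivalences intertwine this action with that of Theorem~\ref{thm:action}.

The integral forms constructed in \cite[\S\S5.7--5.8]{RW1} concern the principal block over a field, and are defined over a localization of $\Z$. In Theorem~\ref{thm:asph} no prime is inverted, every block is covered, and the same category describes the tilting modules over $\OO$. Over a field the substitution $\delta=p=0$ respects the grading, so the tilting modules in all blocks, and the translation functors between them, have graded lifts.

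\subsection{The Andersen filtration}

Let $M$ be a tilting $G_\OO$-module. Andersen's filtration \cite{An} is defined by the $p$-adic divisibility of the pairing
\[
\Hom(\Delta(\nu),M)\times\Hom(M,\nabla(\nu))\to\OO.
\]
We show that this pairing is the value at $\delta=p$ of the local intersection form of a parity complex (Corollary~\ref{cor:andersen}). This is a modular counterpart of Soergel's description for category $\mathcal O$ \cite{So2}.

For example, let $G=\mathrm{SL}_2$ and $\lambda=0$, and let $s_0$ be the affine simple reflection. The two standard maps $R\to B_{s_0}\to R$ compose to $\pm(\delta-\theta)$ with $\theta\in\bY$. This specializes to $\pm p$, which is, up to a unit, the composite $\Delta(0)\to\Til(2p-2)\to\nabla(0)$.

\subsection{Relation to earlier work}

The tilting character formula of \cite{RW1} was proved for $p>h$ in \cite{AMRW}, and for all $p$ by Riche and Williamson \cite{RW2}. The latter proof applies Treumann's Smith theory \cite{Tr} (see also \cite{LL}) to the Iwahori--Whittaker model of the Satake category \cite{BGMRR}. Section~\ref{sec:loc} follows its strategy, with the Smith category replaced by inversion of an equivariant parameter so that the argument works over $\OO$. Over $k$, the equivalence of Corollary~\ref{cor:equiv} is a reformulation of the main results of \cite{RW2}. These results do not describe the translation functors.

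The idea of computing a translation functor from the fixed points of a correspondence is Ciappara's \cite{Ci}. He carries it out for $p>h$, between a regular block and a subregular block. Section~\ref{sec:transl} extends it to arbitrary pairs of blocks. Convolution in Smith categories is also studied in \cite{AS}, with applications in good characteristic.

In type $A$, Elias and Losev \cite{EL} describe representation categories in arbitrary characteristic by singular Soergel bimodules, using Kac--Moody actions. The Hecke category over $\Z_p[\delta]$ and the relation of its specializations to tilting modules are discussed by Williamson \cite{Wi2}.

Proposition~\ref{prop:H} is an integral instance of the full faithfulness of total cohomology, which goes back to Soergel \cite{So1}; see \cite{Ab} for singular versions. Proposition~\ref{prop:av} extends a theorem of \cite[\S11]{RW1}. Its proof uses neither diagrammatics nor Demazure surjectivity, so it applies to all primes.

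\begin{rmk}
The $2$-category in Theorem~\ref{thm:action} is defined geometrically, and we do not give a presentation of it by generators and relations. For $p>5$ it can be replaced by the $2$-category of singular Soergel bimodules; see Remark~\ref{rmk:algebraic}. For $p=2$ we do not descend the results to $\Z_2$ or $\F_2$.
\end{rmk}

\subsection{Organization of the paper}

Part~\ref{pt:action} proves Theorem~\ref{thm:action} and Part~\ref{pt:bim} proves Theorem~\ref{thm:asph}. References to \cite{RW1} use the numbering of its arXiv version.

\part{The action of the Hecke $2$-category}\label{pt:action}

\noindent\textbf{Overview.} Section~\ref{sec:whit} introduces categories $\cW_J$ of Whittaker parity complexes, on which $\cH$ acts by convolution. Section~\ref{sec:loc} identifies $\cW_{J_\lambda}\atp\Lambda$ with $\Tilt_\lambda(G_\Lambda)$. Section~\ref{sec:transl} computes the translation functors in these terms and extends the action to all modules.

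\section{Whittaker parity complexes}\label{sec:whit}

\subsection{Even complexes}\label{ss:even}

We work with \'etale $\OO$-sheaves with finite-dimensional support on ind-varieties over $\F$, and we trivialize the Tate twist. We write $D_K(V)$ for the bounded constructible $K$-equivariant derived category, and $\Hom^\bullet(\cE,\cF)=\bigoplus_n\Hom(\cE,\cF[n])$.

The following situation will occur several times. The group $K$ is $\Gm$ or $\hP_\varnothing$, so that $A=\mathsf H^\bullet_K(\pt)$ is a polynomial ring over $\OO$ with generators in degree $2$. The space $V$ is stratified by $K$-stable affine spaces $j_a\colon V_a\to V$. Some strata are called \emph{relevant}, and each of these carries an equivariant rank one local system $\cL_a$. We put $\Delta_a=j_{a!}\cL_a$ and $\nabla_a=j_{a*}\cL_a$, with no shift. Then $\Hom^\bullet(\Delta_a,\nabla_b)$ is $A$ if $a=b$ and zero otherwise.

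A complex $\cE$ is \emph{$*$-even} if $j_a^*\cE$ is a finite direct sum of even shifts of $\cL_a$ for relevant $a$, and is zero for all other $a$. Equivalently, $\cE$ is an iterated extension of even shifts of the $\Delta_a$. We define \emph{$!$-even} complexes in the same way using $j_a^!$ and $\nabla_a$. A complex is \emph{even} if it is both. Induction on the number of strata gives the following, as in \cite[\S2]{JMW}.

\begin{lem}\label{lem:parity}
Let $\cE$ be $*$-even and $\cF$ be $!$-even.
\begin{enumerate}
\item $\Hom^\bullet(\cE,\cF)$ is free of finite rank over $A$ and lies in even degrees. Hence $\Hom^\bullet(-,\cF)$ takes triangles of $*$-even complexes to short exact sequences, and $\Hom^\bullet(\cE,-)$ does so for $!$-even complexes.
\item If $\cE$ and $\cF$ are supported on a closed union of strata in which $V_a$ is open, then $\Hom^\bullet(\cE,\cF)\to\Hom^\bullet(j_a^*\cE,j_a^*\cF)$ is surjective.
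\end{enumerate}
\end{lem}

\subsection{Partial affine flag varieties}

For finitary $I\subset J$, the projection $q_I^J\colon\Fl_I\to\Fl_J$ is smooth and proper. Convolution defines associative $\OO[\delta]$-bilinear bifunctors $D_{\Gm}(\Fl_I)\times D_{\hP_I}(\Fl_J)\to D_{\Gm}(\Fl_J)$. Since $P_I\cap P_J=P_{I\cap J}$, we have
\begin{equation}\label{eq:conv}
\cF\star\cB_{I,J}\cong (q_{I\cap J}^J)_*(q_{I\cap J}^I)^*\cF
\end{equation}
for any finitary $I,J$. In particular, $-\star\cB_{J,I}$ is both left and right adjoint to $-\star\cB_{I,J}$, up to even shifts.

Let $U\subset H(\F[\![z]\!])$ be the preimage of the unipotent radical of the \emph{positive} Borel subgroup. Let $\chi\colon U\to\mathbb G_{\mathrm a}$ be evaluation at $z=0$ followed by a character that is nontrivial on each simple root subgroup. It is invariant under loop rotation. The $U$-orbits on $\Fl_J$ are $\Gm$-stable affine spaces $\sZ_x$, with $x\in W/W_J$.

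Call $x$ relevant if $\chi$ is trivial on the stabilizer of the point $xP_J$. This means that $x$ sends the facet of type $J$ into the open dominant chamber, or equivalently that $xW_J\subset\fW$. Then $\chi$ descends to a $\Gm$-invariant function on $\sZ_x$, and we let $\cL_x$ be the pullback along it of a fixed nontrivial Artin--Schreier local system. A $(U,\chi)$-equivariant complex has zero stalks and costalks on the orbits that are not relevant. We are in the situation of \S\ref{ss:even}, with $K=\Gm$.

\begin{lem}\label{lem:pushpull}
The functors $-\star\cB_{I,J}$ preserve $*$-even complexes and $!$-even complexes.
\end{lem}

\begin{proof}
By \eqref{eq:conv} it suffices to treat $q^*$ and $q_*=q_!$, where $q=q_I^J$ with $I\subset J$. If $x\in W/W_J$ is relevant, then each orbit $\sZ_y$ in $q^{-1}(\sZ_x)$ is relevant, the map $\sZ_y\to\sZ_x$ is smooth with affine spaces as fibres, and $\cL_y$ is the pullback of $\cL_x$. So $q^*\Delta_x$ is an iterated extension of these $\Delta_y$, and $q^!\nabla_x$ is an iterated extension of even shifts of the $\nabla_y$. Moreover $q^!$ is an even shift of $q^*$.

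For the same $y$, the complexes $q_!\Delta_y$ and $q_*\nabla_y$ are even shifts of $\Delta_x$ and $\nabla_x$. If instead $y$ is relevant but its image is not, then $q_!\Delta_y=q_*\nabla_y=0$ by $(U,\chi)$-equivariance.
\end{proof}

\subsection{The categories $\cW_J$}

Let $\cW_J$ be the graded $\OO[\delta]$-linear category whose objects are the even complexes in $D_{\Gm}(\Fl_J)$, with morphisms $\Hom^\bullet$. By Lemma~\ref{lem:pushpull}, $\cH$ acts on the right on the categories $\cW_J$.

The closure of $\sZ_1\subset\Fl_\varnothing$ is the finite flag variety, which contains no other relevant orbit. So $\Xi:=\Delta_1=\nabla_1$ belongs to $\cW_\varnothing$. Put
\[
\cE_s=\cB_{\varnothing,\{s\}}\star\cB_{\{s\},\varnothing},\qquad
\cE_{\uw}=\cE_{s_1}\star\cdots\star\cE_{s_n},\qquad
\cE_{\uw}^J=(q_\varnothing^J)_*\cE_{\uw}.
\]
Thus $\cE_s$ is the constant sheaf on $P_{\{s\}}/P_\varnothing$.

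\begin{lem}\label{lem:indec}
For each relevant $x\in W/W_J$ there is an indecomposable even complex $\cF_x$, supported on $\overline{\sZ_x}$, whose restriction to $\sZ_x$ is $\cL_x$. It is a summand of $\Xi\star\cE^J_{\ux}$ for any reduced expression $\ux$ of the minimal element of the coset. Every even complex is a direct sum of even shifts of the $\cF_x$. The ring $\End^\bullet(\cF_x)\atp\OO$ is local.
\end{lem}

\begin{proof}
The complex $\Xi\star\cE^J_{\ux}$ is even by Lemma~\ref{lem:pushpull}. Let $w_0$ be the longest element of $\Wf$, and let $x$ also denote the minimal element of its coset. The orbit $\sZ_x$ is the $w_0$-translate of the Schubert cell of $w_0x$. Since $xW_J\subset\fW$, lengths add in $w_0x$, and $w_0x$ is minimal in $w_0xW_J$. Hence the convolution map from the twisted product of $\sZ_1$ with the Bott--Samelson variety of $\ux$ has image in $\overline{\sZ_x}$ and is an isomorphism over $\sZ_x$. This gives the existence of $\cF_x$. The classification of even complexes follows from Lemma~\ref{lem:parity}(2) by the argument of \cite[Theorem~2.12]{JMW}.

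The ring $\End^\bullet(\cF_x)\atp\OO$ is finite over $\OO$, and its reduction modulo the maximal ideal is $\End^\bullet(\cF_x)\otimes_{\delta=0}k$. This is a nonzero finite-dimensional graded algebra whose degree zero part is a quotient of the local ring $\End(\cF_x)$. Such an algebra is local \cite[Theorem~3.1]{GG}.
\end{proof}

\section{Localization and tilting modules}\label{sec:loc}

\subsection{Inverting the equivariant parameter}

We now use a second copy of $\Gm$, with $\mathsf H^\bullet_{\Gm}(\pt)=\OO[\hbar]$. If it acts on $V$, let $D_\hbar(V)$ be the category with the same objects as $D_{\Gm}(V)$, in which $\Hom_\hbar(\cE,\cF)$ is the degree zero part of $\Hom^\bullet(\cE,\cF)[\hbar^{-1}]$. The shift $[2]$ is isomorphic to the identity of $D_\hbar(V)$. Inverse images, direct images and tensor products are $\OO[\hbar]$-linear, so they descend to these categories.

\begin{lem}\label{lem:loc}
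Let $V$ be a closed $\Gm$-stable subvariety of a projective space with a linear action. Let $i\colon V^{\mu_p}\to V$ be the inclusion of the fixed points of the group $\mu_p$ of $p$-th roots of unity. The maps $i_*i^!\cE\to\cE\to i_*i^*\cE$ are isomorphisms in $D_\hbar(V)$. Consequently, on the categories $D_\hbar$ the functor $i^*$ is fully faithful, the map $i^!\to i^*$ is invertible, and $i^*$ commutes with direct image along equivariant maps between such varieties.
\end{lem}

\begin{proof}
Choose homogeneous coordinates $x_a$ of weights $n_a$. The complement $j\colon V'\to V$ of $V^{\mu_p}$ is covered by the open sets $\{x_ax_b\neq0\}$ with $p\nmid n_a-n_b$. On such a set, $x_a/x_b$ trivializes the equivariant line bundle of weight $\pm(n_a-n_b)$. So $(n_a-n_b)\hbar=0$ there, and hence $\hbar=0$.

A class that vanishes on each member of a finite open cover is nilpotent. Therefore a power of $\hbar$ kills $j_!j^*\cE$ and $j_*j^*\cE$, which proves the first claim. The remaining claims follow from it by adjunction and by applying $i^*$ or a direct image.
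\end{proof}

\subsection{The Iwahori--Whittaker model}

The group $G$ is a quotient, by a central split torus, of a group with simply connected derived subgroup. Every block of $G$ is a block of that group, with the same translation functors. So we may and do assume that there is $\varsigma\in\bX$ with $\langle\varsigma,\alpha^\vee\rangle=1$ for all simple roots $\alpha$. Then $w\bullet\lambda$ can be computed with $\varsigma$ in place of $\rho$.

We use the following standard facts \cite[Chapters II.B and II.E]{Ja}. The group $\Ext^n(\Delta(\nu),\nabla(\nu'))$ is $\Lambda$ if $n=0$ and $\nu=\nu'$, and is zero otherwise. Tensor products of tilting modules are tilting. The module $\Til(\nu)$ has a local endomorphism ring and is compatible with extension of scalars from $\OO$ to $\Lambda$. So is $\Hom(M,N)$, when $M$ has a Weyl filtration and $N$ has a good filtration. Finally,
\begin{equation}\label{eq:Kb}
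K^{\mathrm b}\Tilt_\lambda(G_\Lambda)\simto D^{\mathrm b}\Rep_\lambda(G_\Lambda).
\end{equation}

Let $G^\vee$ be the dual group over $\F$, and $\Gr$ its affine Grassmannian, with the loop rotation action of $\Gm$. The group $LH$ acts on $\Gr$ through $H\to G^\vee$. For $\nu\in\bX$, let $L_\nu\in\Gr$ be the point defined by $z^\nu$, and let $\Gr_\nu$ be its $U$-orbit. As above, $\Gr_\nu$ is an affine space. It is relevant exactly when $\nu$ is strictly dominant, and we then have objects $\Delta^{\Gr}_\nu$ and $\nabla^{\Gr}_\nu$. For $\nu$ dominant, $\Gr_\nu$ is dense in the $G^\vee(\F[\![z]\!])$-orbit $\Gr^\nu$. Closed finite unions of orbits satisfy the hypothesis of Lemma~\ref{lem:loc}.

We use two theorems.
\begin{itemize}
\item[(S1)] \cite{MV} Over $\OO$ and over $k$ there is a monoidal equivalence $\Sat$ from $G$-modules to $G^\vee(\F[\![z]\!])$-equivariant perverse sheaves on $\Gr$. On $\OO$-free modules it commutes with reduction to $k$. These perverse sheaves are canonically equivariant for $G^\vee(\F[\![z]\!])\rtimes\Gm$ \cite[Proposition~2.2]{MV}. The sheaf $\Sat(\Til(\nu))$ is supported on $\overline{\Gr^\nu}$, and its restriction to $\Gr^\nu$ is $\OO[\langle\nu,2\rho^\vee\rangle]$.
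\item[(S2)] \cite[Theorem~3.9]{BGMRR} Over $k$, the functor $M\mapsto\Delta^{\Gr}_\varsigma\star\Sat(M)$ is fully faithful. It sends $\Delta(\nu)$ and $\nabla(\nu)$ to the shifts of $\Delta^{\Gr}_{\nu+\varsigma}$ and $\nabla^{\Gr}_{\nu+\varsigma}$ by $\langle\nu,2\rho^\vee\rangle$.
\end{itemize}

For $\lambda\in\overline C$ define
\[
\Psi_\lambda\colon\Rep_\lambda(G_\OO)\to D_{\Gm}(\Gr),\qquad
\Psi_\lambda(M)=\Delta^{\Gr}_\varsigma\star\Sat(M)[-\langle\lambda,2\rho^\vee\rangle].
\]

\begin{lem}\label{lem:satake}
For dominant $\nu\in W\bullet\lambda$, the complexes $\Psi_\lambda(\Delta(\nu))$ and $\Psi_\lambda(\nabla(\nu))$ are isomorphic to the shifts of $\Delta^{\Gr}_{\nu+\varsigma}$ and $\nabla^{\Gr}_{\nu+\varsigma}$ by the even integer $\langle\nu-\lambda,2\rho^\vee\rangle$. If $M$ has a Weyl filtration and $N$ has a good filtration, then
\[
\Hom_G(M,N)\simto\Hom_\hbar(\Psi_\lambda M,\Psi_\lambda N).
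\]
\end{lem}

\begin{proof}
The integer is even because $\nu-\lambda\in\Z\Phi$. The complex $\Psi_\lambda(\Delta(\nu))$ is $(U,\chi)$-equivariant, and (S2) describes its derived reduction to $k$. By Nakayama's lemma its stalks vanish outside $\Gr_{\nu+\varsigma}$, and on that orbit it is a shifted rank one Whittaker local system. The $\Gm$-equivariant structure on this local system is unique, since $\Gm$ is connected. This proves the claim for $\Delta(\nu)$. For $\nabla(\nu)$ use costalks.

It follows that $\Psi_\lambda M$ is $*$-even and $\Psi_\lambda N$ is $!$-even. By Lemma~\ref{lem:parity}(1), both sides of the last map are exact along the filtrations of $M$ and $N$. So we may take $M=\Delta(\nu)$ and $N=\nabla(\nu')$. Both sides vanish if $\nu\ne\nu'$. If $\nu=\nu'$, both are free of rank one, and the map is nonzero modulo the maximal ideal by (S2).
\end{proof}

\subsection{Fixed points}

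For $\lambda\in\overline C$ and $J=J_\lambda$, consider
\[
\iota_\lambda\colon\Fl_J\to\Gr,\qquad g(z)P_J\mapsto g(z^p)\cdot L_{\lambda+\varsigma}.
\]
The next lemma is in \cite[\S4]{RW2}. We recall the argument.

\begin{lem}\label{lem:fixed}
The maps $\iota_\lambda$ are well defined, and they induce a universal homeomorphism $\bigsqcup_{\lambda\in\overline C}\Fl_{J_\lambda}\to\Gr^{\mu_p}$. The preimage of $\Gr_{x\bullet\lambda+\varsigma}$ is $\sZ_x\subset\Fl_{J_\lambda}$, which embeds in it as a linear subspace. The orbit $\sZ_x$ is relevant if and only if $x\bullet\lambda$ is dominant, and then the local system on $\Gr_{x\bullet\lambda+\varsigma}$ restricts to $\cL_x$.
\end{lem}

\begin{proof}
Let $LH$ act on $\Gr$ through $g(z)\mapsto g(z^p)$, and let $z^\gamma$ represent $t_\gamma\in W$. Then $x\in W$ sends $L_{\lambda+\varsigma}$ to $L_{x\bullet\lambda+\varsigma}$. The stabilizer of $L_{\lambda+\varsigma}$ contains $P_\varnothing$, so it is a standard parahoric subgroup, and therefore equals $P_{J_\lambda}$.

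The orbit $\Gr_\nu$ is equivariantly a product of affine root subgroups $\{u_\beta(cz^m)\mid c\in\F\}$ of $U$, on which $\Gm$ acts with weight $-m$. Its $\mu_p$-fixed locus is the product of those with $p\mid m$, which is the orbit of $L_\nu$ under the elements $u(z^p)$, $u\in U$. Every $\nu\in\bX$ equals $x\bullet\lambda+\varsigma$ for a unique $\lambda\in\overline C$ and a unique $x\in W/W_{J_\lambda}$. So our map is bijective. It is also proper, hence a universal homeomorphism. The last assertions hold because $u(z)\mapsto u(z^p)$ preserves $\chi$.
\end{proof}

Write $\Fl_J^{(p)}$ for $\Fl_J$ with $t\in\Gm$ acting as rotation by $t^p$. Then $\iota_\lambda\colon\Fl_J^{(p)}\to\Gr$ is equivariant. Restriction along $t\mapsto t^p$ gives a functor
\[
\pi^*\colon D_{\Gm}(\Fl_J)\to D_{\Gm}(\Fl_J^{(p)}),
\]
which commutes with the usual sheaf operations and sends $\delta$ to $p\hbar$.

\begin{lem}\label{lem:basechange}
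If $\cE$ is $*$-even and $\cF$ is $!$-even in $D_{\Gm}(\Fl_J)$, then $\pi^*$ induces an isomorphism
\[
\Hom^\bullet(\cE,\cF)\atp\OO\simto\Hom_\hbar(\pi^*\cE,\pi^*\cF),
\]
compatible with composition.
\end{lem}

\begin{proof}
The map $\OO[\hbar]\otimes_{\OO[\delta]}\Hom^\bullet(\cE,\cF)\to\Hom^\bullet(\pi^*\cE,\pi^*\cF)$ is bijective for $\cE=\Delta_x$ and $\cF=\nabla_y$. By Lemma~\ref{lem:parity}(1) it is bijective in general. If $Q$ is an evenly graded $\OO[\delta]$-module, then sending $m\in Q^{2n}$ to $\hbar^{-n}\otimes m$ identifies $Q/(\delta-p)Q$ with the degree zero part of $\OO[\hbar^{\pm1}]\otimes_{\OO[\delta]}Q$.
\end{proof}

\subsection{Comparison of tilting modules and parity complexes}

Let $J=J_\lambda$, and define
\[
\Loc_\lambda=\iota_\lambda^*\circ\Psi_\lambda\colon\Rep_\lambda(G_\OO)\to D_\hbar(\Fl_J^{(p)}).
\]
If $M\in\Rep_\lambda(G_\OO)$ has a Weyl filtration, then Lemmas~\ref{lem:satake} and~\ref{lem:fixed} show that
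\begin{equation}\label{eq:vanish}
\iota_{\lambda'}^*\Psi_\lambda(M)=0\qquad\text{for }\lambda'\neq\lambda.
\end{equation}

\begin{prop}\label{prop:compare}
\begin{enumerate}
\item If $M$ has a Weyl filtration and $N$ has a good filtration, then $\Hom_G(M,N)\simto\Hom_\hbar(\Loc_\lambda M,\Loc_\lambda N)$.
\item For relevant $x$, the functor $\Loc_\lambda$ sends $\Delta(x\bullet\lambda)$, $\nabla(x\bullet\lambda)$ and $\Til(x\bullet\lambda)$ to objects isomorphic to $\pi^*\Delta_x$, $\pi^*\nabla_x$ and $\pi^*\cF_x$ respectively.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from Lemmas~\ref{lem:loc} and~\ref{lem:satake} and \eqref{eq:vanish}.

For (2), put $\nu=x\bullet\lambda$ and $\iota=\iota_\lambda$. By base change and Lemma~\ref{lem:fixed} we have $\iota^*\Delta^{\Gr}_{\nu+\varsigma}\cong\pi^*\Delta_x$. Using purity as well, $\iota^!\nabla^{\Gr}_{\nu+\varsigma}$ is an even shift of $\pi^*\nabla_x$. Since $\iota^!\cong\iota^*$ after inverting $\hbar$, this settles the first two cases. It also shows that $\iota^*$ preserves $*$-even complexes and that $\iota^!$ preserves $!$-even complexes.

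Let $\cG=\Psi_\lambda(\Til(\nu))$. This complex is even, is supported on $\overline{\Gr_{\nu+\varsigma}}$, and has rank one on $\Gr_{\nu+\varsigma}$. So $\iota^*\cG$ is $*$-even, $\iota^!\cG$ is $!$-even, and $\pi^*\cF_x$ is even. All three are supported on $\iota^{-1}(\overline{\Gr_{\nu+\varsigma}})$, in which $\sZ_x$ is open, and all three restrict to even shifts of $\cL_x$ on $\sZ_x$. Lemma~\ref{lem:parity}(2) provides morphisms
\[
f\colon\iota^*\cG\to\pi^*\cF_x,\qquad g\colon\pi^*\cF_x\to\iota^!\cG
\]
in $D_\hbar(\Fl^{(p)}_J)$ whose restrictions to $\sZ_x$ are invertible.

Let $c\colon\iota^!\cG\to\iota^*\cG$ be the isomorphism of Lemma~\ref{lem:loc}. The ring $\End_\hbar(\iota^*\cG)$ is local by (1), and $\End_\hbar(\pi^*\cF_x)$ is local by Lemmas~\ref{lem:indec} and~\ref{lem:basechange}. Restriction to $\sZ_x$ maps each of them onto $\End_\hbar(\cL_x)=\OO$, and sends $cgf$ and $fcg$ to units. So $cgf$ and $fcg$ are invertible, and $f$ is an isomorphism.
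\end{proof}

\begin{cor}\label{cor:equiv}
There is an equivalence $e_\lambda\colon\cW_{J_\lambda}\atp\Lambda\simto\Tilt_\lambda(G_\Lambda)$ sending $\cF_x$ to $\Til(x\bullet\lambda)$. It is compatible with extension of scalars from $\OO$, and for $\Lambda=\OO$ it satisfies $\Loc_\lambda\circ\, e_\lambda\cong\pi^*$. There are isomorphisms, natural in $\cF$,
\begin{equation}\label{eq:costalk}
\Hom_G(\Delta(x\bullet\lambda),e_\lambda\cF)\cong\Hom^\bullet(\Delta_x,\cF)\atp\Lambda.
\end{equation}
\end{cor}

\begin{proof}
By Lemmas~\ref{lem:indec} and~\ref{lem:basechange} and Proposition~\ref{prop:compare}, the functors $\pi^*$ and $\Loc_\lambda$ embed $\cW_J\atp\OO$ and $\Tilt_\lambda(G_\OO)$ fully faithfully in $D_\hbar(\Fl_J^{(p)})$, with the same essential image. The same statements give \eqref{eq:costalk} over $\OO$. Now extend scalars.
\end{proof}

Applying Lemma~\ref{lem:basechange} and Proposition~\ref{prop:compare} to morphisms into $\nabla_x$ as well, we obtain the following.

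\begin{cor}\label{cor:andersen}
Let $\Lambda=\OO$, let $M=e_\lambda\cF$ and let $\nu=x\bullet\lambda$ be dominant. Up to a unit, the pairing $\Hom(\Delta(\nu),M)\times\Hom(M,\nabla(\nu))\to\OO$ is the specialization at $\delta=p$ of the local intersection form
\[
\Hom^\bullet(\Delta_x,\cF)\times\Hom^\bullet(\cF,\nabla_x)\to\Hom^\bullet(\Delta_x,\nabla_x)=\OO[\delta].
\]
\end{cor}

\section{Translation functors}\label{sec:transl}

\subsection{A lemma on alcoves}

Fix $\lambda,\mu\in\overline C$. Put $I=J_\lambda$ and $J=J_\mu$, and let $\nu$ be the dominant $\Wf$-conjugate of $\mu-\lambda$. The following is a form of \cite[Lemma~II.7.7]{Ja}.

\begin{lem}\label{lem:alcove}
If $w\in W$ and the dominant conjugate of $w\bullet\mu-\lambda$ is $\le\nu$, then $w\in W_IW_J$.
\end{lem}

\begin{proof}
Choose a $\Wf$-invariant Euclidean norm on $\bX\otimes\mathbb R$, and put $d(w)=|w\bullet\mu-\lambda|$. This depends only on $W_IwW_J$, and the hypothesis gives $d(w)\le d(1)$.

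If $s\in S$ and $sw<w$, then the wall of $s$ weakly separates $\lambda$ from $w\bullet\mu$. So $d(sw)\le d(w)$, with equality only if one of the two points lies on the wall. By induction, $d(w')\geq d(1)$ for all $w'\in W$.

Now suppose that $w\neq1$ is minimal in its double coset, and choose $s$ with $sw<w$. Neither point lies on the wall of $s$, since otherwise $sw$ would be in the same double coset. Hence $d(w)>d(sw)\geq d(1)$, a contradiction.
\end{proof}

\subsection{Translation as convolution}

\begin{prop}\label{prop:transl}
There is an isomorphism of functors $T_\lambda^\mu\circ e_\lambda\cong e_\mu\circ(-\star\cB_{I,J})$.
\end{prop}

\begin{proof}
We may assume that $\Lambda=\OO$. Put $q=q_{I\cap J}^I$ and $q'=q_{I\cap J}^J$. By \eqref{eq:conv} and Corollary~\ref{cor:equiv}, it suffices to construct an isomorphism
\begin{equation}\label{eq:goal}
\Loc_\mu(T_\lambda^\mu M)\cong q'_*q^*\Loc_\lambda(M)
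\end{equation}
that is natural in $M\in\Tilt_\lambda(G_\OO)$. We compute $\iota_\mu^*\bigl(\Psi_\lambda(M)\star\Sat(\Til(\nu))\bigr)$ in two ways.

First, $\Sat$ is monoidal, and $M\otimes\Til(\nu)$ is the direct sum of the tilting modules $\pr_{\mu'}(M\otimes\Til(\nu))$. By \eqref{eq:vanish}, only $\mu'=\mu$ contributes. We obtain
\[
\Loc_\mu(T_\lambda^\mu M)[\langle\mu-\lambda,2\rho^\vee\rangle].
\]

Second, let $Z\subset\Gr$ be a closed finite union of orbits supporting $\Psi_\lambda(M)$. Let $V\subset Z\times\Gr$ be the projective variety of pairs in relative position $\le\nu$, with projections $p_1$ and $p_2$. By the definition of convolution,
\[
\Psi_\lambda(M)\star\Sat(\Til(\nu))=p_{2*}(p_1^*\Psi_\lambda(M)\otimes\cK),
\]
where $\cK$ is the $\Gm$-equivariant complex on $V$ obtained by twisting $\Sat(\Til(\nu))$. On the open set of pairs in relative position exactly $\nu$, it is the constant sheaf $\OO[\langle\nu,2\rho^\vee\rangle]$. By Lemma~\ref{lem:loc}, we may restrict to $V^{\mu_p}$ before taking the direct image. By \eqref{eq:vanish}, we need only consider the points of $V$ in $\iota_\lambda(\Fl_I)\times\iota_\mu(\Fl_J)$.

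The diagonal $LH$-orbits on $\Fl_I\times\Fl_J$ are indexed by $W_I\backslash W/W_J$. The orbit of $w$ contains the pair $(L_{\lambda+\varsigma},L_{w\bullet\mu+\varsigma})$, so its relative position in $\Gr$ is the dominant conjugate of $w\bullet\mu-\lambda$. By Lemma~\ref{lem:alcove}, only the orbit of $w=1$ can meet $V$. This orbit is the image of the closed embedding $(q,q')\colon\Fl_{I\cap J}\to\Fl_I\times\Fl_J$. Its relative position is exactly $\nu$, so $\cK$ is constant on it. The second computation therefore gives
\[
q'_*q^*\Loc_\lambda(M)[\langle\nu,2\rho^\vee\rangle].
\]

The two shifts have the same parity, since $\nu-(\mu-\lambda)\in\Z\Phi$. All the isomorphisms used are natural in $M$ and compatible with enlarging $Z$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:action}}

The action of $\cH$ on the categories $\cW_J$ is $\OO[\delta]$-linear. It therefore induces an action on the categories $\cW_J\atp\Lambda$, in which $\delta$ acts as $p$. Transport this action along the equivalences $e_\lambda$, pass to homotopy categories and apply \eqref{eq:Kb}. We obtain an action on the categories $D^{\mathrm b}\Rep_\lambda(G_\Lambda)$. By Proposition~\ref{prop:transl}, $\cB_{J_\lambda,J_\mu}$ acts by $T_\lambda^\mu$. It remains to show that the functor $\Theta$ attached to an arbitrary $\cE\in\cH(J_\lambda,J_\mu)$ is t-exact. The action then restricts to the hearts.

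Let $X$ be a bounded complex of tilting modules. The complex $\Hom_G(\Delta(\nu),X)$ computes $R\Hom(\Delta(\nu),X)$. A nonzero module receives a nonzero map from $\Delta(\nu)$, where $\nu$ is one of its maximal weights. Hence $X\in D^{\geq0}$ if and only if none of the complexes $\Hom_G(\Delta(\nu),X)$ has cohomology in negative degrees.

Let $\cE'\in\cH(J_\mu,J_\lambda)$ be given by the reversed sequence of finitary subsets. Then $-\star\cE'$ is left and right adjoint to $-\star\cE$, up to even shifts. For relevant $y\in W/W_{J_\mu}$ we thus have, up to shift,
\[
\Hom^\bullet(\Delta_y,\cF\star\cE)\cong\Hom^\bullet(\Delta_y\star\cE',\cF),
\]
naturally in $\cF\in\cW_{J_\lambda}$. By Lemma~\ref{lem:pushpull}, $\Delta_y\star\cE'$ is an iterated extension of even shifts of objects $\Delta_x$. By Lemma~\ref{lem:parity}(1), the right-hand side has a finite filtration, functorial in $\cF$, whose subquotients are shifts of the free $\OO[\delta]$-modules $\Hom^\bullet(\Delta_x,\cF)$. By freeness, this filtration survives specialization.

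Using \eqref{eq:costalk}, we conclude that the complex $\Hom_G(\Delta(y\bullet\mu),\Theta X)$ has a finite filtration whose subquotients are complexes $\Hom_G(\Delta(x\bullet\lambda),X)$. So $\Theta$ preserves $D^{\geq0}$. The same argument applies to its right adjoint, which is attached to $\cE'$. It follows that $\Theta$ also preserves $D^{\le0}$. \qed

\part{Relation to Soergel bimodules}\label{pt:bim}

\noindent\textbf{Overview.} We identify $\OO\otimes\cS_J$ with a full subcategory of $\cH(\varnothing,J)$, using total cohomology. We then show that convolution with $\Xi$ realizes the antispherical quotient. In this part $J$ is any finitary subset, and the group $G$ reappears only in \S\ref{ss:proof-asph}.

\section{The antispherical category}

We stratify $\Fl_J$ by the Schubert cells $\sX_x$, that is, by the $P_\varnothing$-orbits. Declare all of them relevant, with the constant local systems, and take $K=\hP_\varnothing$ in \S\ref{ss:even}. The complexes $\cE^J_{\uw}$ are even in this sense, by the argument of Lemma~\ref{lem:pushpull}.

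\subsection{Total cohomology}

The maximal torus of $\hP_\varnothing$ has character lattice $\bY\oplus\Z\delta$. With our convention for loop rotation, $W$ acts on it as in \S\ref{ss:intro-asph}. So $\mathsf H^\bullet_{\hP_\varnothing}(\pt)=R_\OO:=\OO\otimes R$.

For $\cE\in D_{\hP_\varnothing}(\Fl_J)$, let $\bbH(\cE)$ be its equivariant cohomology. It is a left $R_\OO$-module and a right module over $A_J=\mathsf H^\bullet_{\hP_J}(\pt)$. The natural map $A_J\to R_\OO^J$ becomes an isomorphism after inverting $p$.

\begin{prop}\label{prop:H}
The functor $\bbH$ identifies the full subcategory of $\cH(\varnothing,J)$ on the objects $\cE^J_{\uw}$ with $\OO\otimes\cS_J$. For $I\subset J$, the functor $(q_I^J)_*$ corresponds to restriction.
\end{prop}

\begin{proof}
\emph{Objects.} Let $s\in S$, and let $\alpha\in\Phi$ be a root whose reflection is the image of $s$ in $\Wf$. Since $\alpha$ is part of a basis of $\Z\Phi$, there is $y_s\in\bY$ with $y_s(\alpha)=1$. Then $R$ is free over $R^s$, with basis $(1,y_s)$.

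For $\cE=\cE_{\uv}$ and $\cF=\cE^J_{\uw}$, the cup product gives a natural and associative map
\begin{equation}\label{eq:kunneth}
\bbH(\cE)\otimes_{R_\OO}\bbH(\cF)\to\bbH(\cE\star\cF).
\end{equation}
If $\cE=\cE_s$, the target is the cohomology of the pullback of $\cF$ to a $\mathbb P^1$-bundle, and $y_s$ restricts to a generator of $\mathsf H^2$ of each fibre. By the Leray--Hirsch theorem, the target is $\bbH(\cF)\oplus y_s\bbH(\cF)$. It follows that $\bbH(\cE_s)\cong\OO\otimes B_s$ and that \eqref{eq:kunneth} is bijective for $\cE=\cE_s$, hence for all $\cE_{\uv}$. Therefore
\[
\bbH(\cE^J_{\uw})=\bbH(\cE_{\uw})\cong\OO\otimes B_{\uw}.
\]
These modules have no $p$-torsion, so maps between them that commute with $A_J$ also commute with $R^J$. Since $\OO$ is flat over $\Z$, the morphisms in $\OO\otimes\cS_J$ are exactly the $(R_\OO,R_\OO^J)$-bimodule maps between these modules. So $\bbH$ defines a functor to $\OO\otimes\cS_J$, and $(q_I^J)_*$ corresponds to restriction.

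\emph{Morphisms.} We must show that $\bbH$ is bijective on $\Hom^\bullet(\cE^J_{\uv},\cF)$ for $\cF=\cE^J_{\uw}$. The object $\cE_s$ is self-dual up to shift in the monoidal category $\cH(\varnothing,\varnothing)$. By \eqref{eq:kunneth}, $\bbH$ carries the duality maps to duality maps. Moving the factors of $\cE_{\uv}$ across one at a time, we reduce to the case where $\uv$ is empty.

In that case the source is the cohomology of the costalk of $\cF$ at the base point, and the target is
\[
Q=\{m\in\bbH(\cF)\mid am=ma\text{ for all }a\in R^J_\OO\}.
\]
Since $\cF$ is $!$-even, the cohomology of the costalk injects into $\bbH(\cF)$. The quotient has a finite filtration whose subquotients are the cohomologies of the $!$-restrictions of $\cF$ to the cells $\sX_x$ with $x\notin W_J$. Each subquotient is a free left $R_\OO$-module, on which $a\in A_J$ acts on the right as $x(a)$ does on the left.

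The group $W$ acts faithfully on $R$. By Galois theory, for each $x\notin W_J$ there is therefore $a\in A_J$ with $x(a)\neq a$ in $R_\OO$. Hence $Q$ has zero image in the quotient, and so $Q$ is exactly the cohomology of the costalk.
\end{proof}

\subsection{Averaging}

Let $\varepsilon_s$ be the restriction map from $\cE_s$ to the unit object. The functor $\cE_s\star-$ is direct image followed by inverse image along the map $\hP_\varnothing\backslash\Fl_J\to\hP_{\{s\}}\backslash\Fl_J$, and $\varepsilon_s$ induces the counit of this adjunction. Consequently, every morphism from an object $\cE_s\star\cG$ to $\cF$ factors through $\varepsilon_s\star\cF\colon\cE_s\star\cF\to\cF$.

For $\cG\in D_{\hP_\varnothing}(\Fl_J)$ and $\cF=\cE^J_{\uw}$, let $N(\cG,\cF)$ be the cokernel of the map
\[
\bigl(\bY\otimes\Hom^\bullet(\cG,\cF)\bigr)\oplus\bigoplus_{s\in\Sf}\Hom^\bullet(\cG,\cE_s\star\cF)\to\Hom^\bullet(\cG,\cF)
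\]
given by left multiplication and by the $\varepsilon_s$. By the previous paragraph and Proposition~\ref{prop:H},
\begin{equation}\label{eq:N}
N(\cE^J_{\uv},\cE^J_{\uw})=\OO\otimes\Hom_{\cA_J}(\uv,\uw).
\end{equation}

For $s\in\Sf$ we have $\Xi\star\cE_s=0$, because the image of $\sZ_1$ in $\Fl_{\{s\}}$ is not relevant. An element $y\in\bY$, viewed as an endomorphism of the unit object, induces on $\Xi$ multiplication by the equivariant Chern class of the line bundle attached to $y$. This class vanishes on $\sZ_1$, since loop rotation acts trivially on the fibre at the base point. So $\Xi\star-$ induces a map
\[
\alpha_{\cG,\cF}\colon N(\cG,\cF)\to\Hom^\bullet(\Xi\star\cG,\Xi\star\cF).
\]

\begin{prop}\label{prop:av}
The functor $\uw\mapsto\Xi\star\cE^J_{\uw}$ from $\OO\otimes\cA_J$ to $\cW_J$ is fully faithful.
\end{prop}

We first treat a special case. For $x\in W$, let $\mathcal D_x$ be the extension by zero of the constant sheaf on $\sX_x\subset\Fl_\varnothing$. If $x\in\fW$, then $\Xi\star\mathcal D_x\cong\Delta_x$, because lengths add in $w_0x$.

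\begin{lem}\label{lem:av}
For $x\in\fW$ and $\cF=\cE_{\uw}$, the map $\alpha_{\mathcal D_x,\cF}$ is bijective.
\end{lem}

\begin{proof}
We use induction on the length of $\uw$, for all $x$ at once. Suppose that $\uw$ is empty. If $x\neq1$, both sides vanish. If $x=1$, the source is a quotient of $R_\OO/\bY R_\OO=\OO[\delta]$, the target is $\OO[\delta]$, and the map sends $1$ to $1$. So the map is bijective.

Assume the lemma for $\cF$, and let $t\in S$. Adjunction for $-\star\cE_t$ commutes with convolution on the left. It therefore identifies $\alpha_{\mathcal D_x,\cF\star\cE_t}$ with $\alpha_{\cG,\cF}$ up to shift, where $\cG$ is the extension by zero of the constant sheaf on $\sX_x\sqcup\sX_{xt}$. We distinguish two cases.

\emph{Case 1: $xt\notin\fW$.} Then $xt=sx>x$ for some $s\in\Sf$ (see \cite[\S4.1]{RW1}), and $\cG\cong\cE_s\star\mathcal D_x$. So $N(\cG,\cF)=0$ and $\Xi\star\cG=0$.

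\emph{Case 2: $xt\in\fW$.} Write $\{x,xt\}=\{x^-,x^+\}$ with $x^-<x^+$. There is a distinguished triangle $\mathcal D_{x^+}\to\cG\to\mathcal D_{x^-}\to$, which $\Xi\star-$ takes to a triangle $\Delta_{x^+}\to\Xi\star\cG\to\Delta_{x^-}\to$. The complexes $\cF$ and $\cE_s\star\cF$ are even for the Schubert stratification, and $\Xi\star\cF$ lies in $\cW_\varnothing$. By Lemma~\ref{lem:parity}(1) and right exactness of cokernels, the two sequences
\begin{gather*}
N(\mathcal D_{x^-},\cF)\to N(\cG,\cF)\to N(\mathcal D_{x^+},\cF)\to0,\\
0\to\Hom^\bullet(\Delta_{x^-},\Xi\star\cF)\to\Hom^\bullet(\Xi\star\cG,\Xi\star\cF)\to\Hom^\bullet(\Delta_{x^+},\Xi\star\cF)\to0
\end{gather*}
are exact. The maps $\alpha$ send the first to the second, and the outer two are bijective by induction. So the middle one is bijective.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:av}]
By \eqref{eq:N}, we must show that $\alpha$ is bijective for the pair $(\cE^J_{\uv},\cE^J_{\uw})$. If $J=\varnothing$, adjunction moves the factors of $\cE_{\uv}$ to the other side, and we apply Lemma~\ref{lem:av} with $x=1$. It follows that $\alpha_{\cG,\cE_{\uw}}$ is bijective for every summand $\cG$ of an object $\cE_{\uv}$.

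In general, put $q=q_\varnothing^J$. The adjunction $(q^*,q_*)$ commutes with convolution on the left, so it identifies our map with $\alpha_{\cG,\cE_{\uw}}$ for $\cG=q^*q_*\cE_{\uv}$. This $\cG$ is the convolution of $\cE_{\uv}$ with the constant sheaf on $P_J/P_\varnothing$. That constant sheaf is a summand of $\cE_{\ux}$, where $\ux$ is a reduced expression for the longest element of $W_J$. Indeed, the Bott--Samelson resolution is a proper birational map between smooth varieties, so pullback followed by the Gysin map is the identity. The previous paragraph now applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:asph}}\label{ss:proof-asph}

(1) A morphism space $Q$ of $\cA_J$ is a finitely generated graded $\Z[\delta]$-module, being a finitely generated $R$-module killed by $\bY$. By Proposition~\ref{prop:av} and Lemma~\ref{lem:parity}, $\OO\otimes Q$ is free over $\OO[\delta]$. This holds for every prime $p$, with a suitable choice of $\OO$, and $\OO$ is faithfully flat over $\Z_{(p)}$. Hence $\delta$ is injective on $Q$ and $Q/\delta Q$ is torsion-free. Any homogeneous lift of a basis of $Q/\delta Q$ is then a basis of $Q$.

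(2) By Proposition~\ref{prop:av}, $\cA_J\atp\Lambda$ is a full subcategory of $\cW_J\atp\Lambda$. By Lemma~\ref{lem:indec}, the two categories have the same Karoubi envelope, and $\cF_x$ is a summand of the image of a reduced expression for $x$. This holds for every finitary $J$, so $\cH$ acts on these envelopes. Now take $J=J_\lambda$ and apply Corollary~\ref{cor:equiv}. The resulting equivalences are compatible with $\cH$ by the construction of its action on the blocks.

(3) If $I=J_\lambda\subset J=J_\mu$, then $-\star\cB_{I,J}=(q_I^J)_*$. This functor commutes with $\Xi\star-$. It corresponds to restriction by Proposition~\ref{prop:H}, and to $T_\lambda^\mu$ by Proposition~\ref{prop:transl}. \qed

\begin{rmk}\label{rmk:algebraic}
Suppose that $p>5$. Then $p$ is not a torsion prime for the reductive quotient of any $\hP_J$. So $A_J=R_\OO^J$, and $R^I_\OO$ is free over $R^J_\OO$ for $I\subset J$ \cite{De}. For even $\cE$, the Leray--Hirsch theorem gives
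\[
\bbH((q_I^J)^*\cE)\cong\bbH(\cE)\otimes_{R_\OO^J}R_\OO^I.
\]
Hence tensoring on the right with singular Bott--Samelson bimodules for $R_\OO$, in the sense of \cite{Wi1}, preserves the categories $\Kar(\OO\otimes\cS_J)$. It also preserves the antispherical ideals, since these are defined by operations on the left. The induced functors are the convolution functors used above. In this range, Theorem~\ref{thm:action} therefore also holds with $\cH$ replaced by the $2$-category of singular Bott--Samelson bimodules.
\end{rmk}

\end{document}
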